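\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbf}
\newcommand{\mr}{\mathrm}
\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] {#1} \end{enumerate}}
\newcommand{\Fr}{\mathrm{Frob}}
\newcommand{\Sc}{\mathrm{sc}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\Tr}{\mathrm{Tr}}
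\newcommand{\isom}{\xrightarrow{\,\sim\,}}
\numberwithin{equation}{section}

\begin{document}

\title[Small depth for wildly ramified groups]{On representations of small depth of wildly ramified $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, below an explicit bound on the depth, a wildly ramified reductive $p$-adic group has the same representation theory as a tamely ramified group. The latter is dual to the fixed points of wild inertia on the dual group, so in general it has another Dynkin type: for instance ${}^2E_6$ is matched with $F_4$, and ${}^3D_4$ with $G_2$. We construct isomorphisms of Hecke rings over $\Z$ and equivalences of categories over $\Z[1/p]$, which respect parabolic induction, discrete series and formal degrees. In particular the depth-zero representation theory of every connected reductive group reduces to that of a tamely ramified group.
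\end{abstract}

\maketitle

\section{Introduction}

Most explicit constructions in the local Langlands correspondence (LLC) assume that the group splits over a tamely ramified extension. Recent examples are the reduction to depth zero of Dat and Fintzen \cite{DaFi}, Mishra's correspondence for large $p$ \cite{Mis}, and Zhu's categorical correspondence in depth zero for unramified groups \cite{Zhu}. For wildly ramified groups much less is known, and the Moy--Prasad depth fails to match the depth of Langlands parameters already for Weil restrictions \cite{MiPa,AuPl}.

Let $F$ be a non-archimedean local field of residual characteristic $p$, with Weil group $\mb W_F$, ramification subgroups $\mb W_F^s$ and wild inertia group $\mb P_F=\mb W_F^{0+}$. Our point of departure is the following result of Solleveld and Xu.

\begin{thm}\label{thm:SX} \textup{\cite[Proposition 1.3]{SoXu}} \\
For any $F$-torus $\mc T$, with $T=\mc T(F)$, the LLC restricts to an isomorphism
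\[
\Hom (T/T_{0+},\C^\times)\cong H^1\big(\mb W_F/\mb P_F,\,T^{\vee,\mb P_F}\big).
\]
\end{thm}

Thus in depth zero a torus only remembers the subgroup $T^{\vee,\mb P_F}$ of its dual. We prove that the same holds for the entire representation theory of any reductive group, and in a range of positive depths.

Let $\mc G$ be a connected reductive $F$-group that does not split over a tame extension, and write $G=\mc G(F)$. Let $b>0$ be its first wild ramification break, i.e.\ the largest number such that $\mb W_F^b$ and $\mb P_F$ have the same image in $\mr{Aut}(G^\vee)$. We put
\[
\delta=(1-1/p)\,b .
\]
Suppose for the moment that
\begin{equation}\label{eq:C}
G^{\vee,\mb P_F} \text{ is connected,}
\end{equation}
as it is when $\mc G$ is simply connected or adjoint. Then there is a tamely ramified $F$-group $\mc H$ with $H^\vee=G^{\vee,\mb P_F}$, whose inner class is determined by that of $\mc G$. We call it the \emph{tame companion} of $\mc G$. For the quasi-split, simply connected, absolutely simple groups it is as follows.
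\[
\begin{array}{c|ccccc}
p & 2&2&2&2&3\\ \hline
\mc G & SU_{2n} & SU_{2n+1} & {}^2Spin_{2n+2} & {}^2E_6 & {}^3D_4,\ {}^6D_4\\
\mc H & Spin_{2n+1} & Sp_{2n} & Sp_{2n} & F_4 & G_2
\end{array}
\]
For $r<b$, the two L-groups have the same Langlands parameters trivial on $\mb W_F^{r+}$, with the same centralizers (Lemma \ref{lem:par}). So Langlands functoriality for ${}^LH\to{}^LG$ should be a bijection in small depth, although $\mc G$ and $\mc H$ have different dimensions.

To make this precise one needs the right notion of depth for $G$. We identify an apartment $\A$ of $G$ with one of $H$, and we attach to $x\in\A$ an open pro-$p$ subgroup $G_x^{r+}\subset G$. It is an ``upper numbering'' version of the Moy--Prasad group $G_{x,r+}$: on each root subgroup the level is rescaled by the Herbrand function of the field of definition of the root, see \eqref{eq:J}. For $r=0$ it equals $G_{x,0+}$. For a commutative $\Z[1/p]$-algebra $\Lambda$, let $\Rep_\Lambda^{\le r}(G)$ be the category of smooth $\Lambda$-representations that are generated by their $G_x^{r+}$-fixed vectors, $x\in\A$. For $H$ we use the groups $H_{x,r+}$, so $\Rep_\Lambda^{\le r}(H)$ is the usual category of representations of depth at most $r$.

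\begin{thm}[see Theorems \ref{thm:Hecke} and \ref{thm:equiv}]\label{thm:I} \ \\
Assume \eqref{eq:C} and let $0\le r<\delta$.
\enuma{
\item For every $x\in\A$ there is a bijection of double cosets which induces an isomorphism of Hecke rings
\[
\Z\big[G_x^{r+}\backslash G/G_x^{r+}\big]\isom \Z\big[H_{x,r+}\backslash H/H_{x,r+}\big].
\]
\item There is an equivalence of categories $\Rep_\Lambda^{\le r}(G)\cong\Rep_\Lambda^{\le r}(H)$, compatible with central characters, Jacquet restriction and parabolic induction.
\item For $\Lambda=\C$ it preserves supercuspidality, square-integrability modulo the centre and temperedness. If $\mc G$ is semisimple, it preserves formal degrees.
}
\end{thm}

There is no restriction on $p$, on the characteristic of $F$ or on the inner form. For each type in the table $\delta$ can be arbitrarily large. The bound $\delta$ in part (a) cannot be improved in general, see the end of Section \ref{sec:Hecke}. The assumption \eqref{eq:C} is removed by means of a central extension.

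\begin{thm}[see Theorem \ref{thm:general}]\label{thm:II} \ \\
Let $\mc G$ be arbitrary. There exist a tamely ramified reductive $F$-group $\mc H$, a tame induced torus $\mc D$ and a homomorphism $\mc D\to Z(\mc H)$ with $\ker(H^\vee\to D^\vee)=G^{\vee,\mb P_F}$, such that for $0\le r<\delta$
\[
\Rep_\Lambda^{\le r}(G)\cong\{V\in\Rep_\Lambda^{\le r}(H): \mc D(F)\text{ acts trivially on }V\}.
\]
For $r=0$, the left-hand side is the category of all depth-zero representations of $G$.
\end{thm}

The closest earlier result is due to Solleveld \cite{Sol}. Following a remark of Lusztig, he matched the complex \emph{unipotent} representations of a ramified simple group with those of a companion group dual to the fixed points of inertia, by comparing local Dynkin diagrams. The pairs in the above table come from there. Dat and Lanard \cite{DaLa} determined the depth-zero blocks over $\overline\Z[1/p]$ of quasi-split groups, including wild ones. Kazhdan's isomorphism over close fields \cite{Kaz}, which Ganapathy extended to all reductive groups \cite{Gan1,Gan2}, applies in positive depth, but it relates groups with the same root datum. When $\mc G$ is a Weil restriction of a split group, Theorem \ref{thm:I} is a statement of that kind. For $GL_n$, the relation between close fields and wild base change was studied by Takata \cite{Tak}.

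Our proof combines three known phenomena. The norm of a wild extension is nearly additive, as in the theory of the field of norms \cite{Win}. Wild groups resemble exotic pseudo-reductive groups (compare Louren\c co's work \cite{Lou}), which are built from the special isogenies in characteristics 2 and 3. Finally, one can fold a root system modulo $p$ by discarding sums over nontrivial orbits of a $p$-group, as in the Brauer homomorphism; compare \cite{TrVe,ShZh}. From these we obtain isomorphisms $G_x/G_x^{r+}\cong H_x/H_{x,r+}$, given on root subgroups by norm maps.

Theorems \ref{thm:I} and \ref{thm:II} make results about tame groups available for wild ones. For example, in the table $\mc H$ is split, so the main theorem of \cite{Zhu} now describes the depth-zero $\overline{\Q}_\ell$-representations of $G$ in terms of sheaves on the stack of depth-zero parameters. We check that our transfer is consistent with the LLC for tori and with the formal degree conjecture (Corollary \ref{cor:HII}). We do not prove that it is compatible with the Fargues--Scholze parametrization.

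\section{Norm maps for tori and root subgroups}

We fix $r$ with $0\le r<\delta$, and we normalize the valuation $v$ by $v(F^\times)=\Z$. Let $F_\nr$ be the maximal unramified extension of $F$ and $\breve F$ its completion. Choose a maximal $F$-split torus $\mc S\subset\mc G$ and a maximal $F_\nr$-split $F$-torus containing it. The centralizer $\mc T$ of the latter is a maximal torus, because $\mc G$ is quasi-split over $F_\nr$. We extend $\mc T$ to a pinning of $\mc G$ over $F_\nr$, and we put $X=X_*(\mc T)$.

Let $K/\breve F$ be the splitting field of $\mc T$ and let $L/\breve F$ be its maximal tame subextension. Then $P=\Gal(K/L)$ is the image of $\mb P_F$ in $\mr{Aut}(G^\vee)$. The image $\Gamma$ of $\mb W_F$ in $\mr{Aut}(L)$ is an extension of $\Z$ by the group $\Gamma_0=\Gal(L/\breve F)$, whose order is prime to $p$, and $L^\Gamma=F$. The residue field of $L$ is algebraically closed. Hence all norm maps between subfields of $K/L$ are surjective, and so is $\Nm_{K/L}:\mc T(K)\to\mc T(L)$ \cite[IX \S5 and X \S7]{Ser}.

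\begin{lem}\label{lem:trace}
Let $L\subset E\subset K$ and $d=[E:L]$.
\enuma{
\item If $E\ne L$, then $v(\Tr_{E/L}z)\ge v(z)+\delta$ for all $z\in E$. Moreover $v(p)\ge\delta$.
\item If $z_i\in E$ and $v(z_i)\ge s$ for all $i$, then
\[
v\Big(\Nm_{E/L}\big(\textstyle\sum_i z_i\big)-\sum_i\Nm_{E/L}(z_i)\Big)\ge ds+\delta .
\]
}
\end{lem}
\begin{proof}
(a) Since $P$ is a $p$-group, $E$ contains a cyclic extension of $L$ of degree $p$. Traces do not decrease valuations, so we may assume that $E$ is that extension. With $e=[L:\breve F]$ we have $\Gal(K/L)^{eb}=P$, so the ramification break $t$ of $E/L$ is at least $eb$. By \cite[V \S3, Lemma 4]{Ser}, $\Tr(\mf p_E^n)=\mf p_L^{m}$ with
\[
m=\lfloor (n+(t+1)(p-1))/p\rfloor\ge (n+t(p-1))/p .
\]
Division by $e$ gives the first claim, and $z=1$ gives the second.

(b) Expand the product of the $d$ conjugates of $\sum_i z_i$. The group $P$ permutes the terms, which all have valuation at least $ds$. The orbits of length one are the $\Nm_{E/L}(z_i)$. The sum over any other orbit is a trace as in part (a).
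\end{proof}

We write $L^\times_{r+}=\{z\in L: v(z-1)>r\}$. If $p=2$, then $-1\in L^\times_{r+}$ by Lemma \ref{lem:trace}(a), and that will allow us to ignore signs. We define
\[
K^{r+}=\{z\in K: v(z-1)>r/|P|\},\qquad \mc T(L)^{r+}=\Nm_{K/L}(X\otimes K^{r+}).
\]
By Lemma \ref{lem:trace}(b), applied to $z=(z-1)+1$, the norm induces an isomorphism
\begin{equation}\label{eq:Gm}
K^\times/K^{r+}\isom L^\times/L^\times_{r+}.
\end{equation}

By \cite[Proposition 4.1]{Hai}, $G^{\vee,P}$ is reductive, it has the same component group as $T^{\vee,P}$, and its neutral component inherits a pinning. So \eqref{eq:C} means that the group of coinvariants $X_P$ is torsion-free. \emph{We assume this until Theorem \ref{thm:general}.} Let $\mc T'$ be the split $L$-torus with $X_*(\mc T')=X_P$, and let $\nu:\mc T\to\mc T'$ be the quotient map.

\begin{lem}\label{lem:torus}
The map $\nu$ induces an isomorphism $\mc T(L)/\mc T(L)^{r+}\isom\mc T'(L)/\mc T'(L)_{r+}$.
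\end{lem}
\begin{proof}
The composite of $\nu$ with the surjection $\Nm_{K/L}:X\otimes K^\times\to\mc T(L)$ sends $\lambda\otimes z$ to $\bar\lambda\otimes\Nm_{K/L}(z)$, so $\nu$ is surjective. By \eqref{eq:Gm} and right exactness of tensor products, the preimage of $\mc T'(L)_{r+}=X_P\otimes L^\times_{r+}$ in $X\otimes K^\times$ is generated by $X\otimes K^{r+}$ and the elements $(\sigma\lambda-\lambda)\otimes z$ with $\sigma\in P$. Such an element has the same norm as $\lambda\otimes\sigma^{-1}(z)/z$, and $\sigma^{-1}(z)/z\in K^{r+}$ by \eqref{eq:Gm}.
\end{proof}

Next we consider the $P$-orbits in the root system of $(\mc G,\mc T)$. An orbit is \emph{multipliable} if it contains two roots whose sum is a root. This happens only if $p=2$ and an element of $P$ acts nontrivially on a component of type $A_{2n}$. We discard the orbits of these sums and we call the set of remaining orbits $\Psi$. It indexes the root subgroups $\mc U_a$ of the quasi-split $L$-group $\mc G$. For $a\in\Psi$ we put
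\[
m_a=\begin{cases}2|a| & a\text{ multipliable,}\\ |a| & \text{otherwise,}\end{cases}
\qquad a'=\frac{m_a}{|a|}\sum_{\alpha\in a}\alpha\;\in X^*(\mc T)^P=X^*(\mc T').
\]
Let $a'^\vee\in X_P$ be the image of $\alpha^\vee$, for $\alpha\in a$. The $a'^\vee$ are the roots of $G^{\vee,P}$, the $a'$ are its coroots, and its Weyl group is $W^P$, where $W=W(\mc G,\mc T)$; see \cite[\S8]{Ste} and \cite{Hai}. Let $\mc H$ be the pinned split $L$-group with torus $\mc T'$, roots $a'$ and coroots $a'^\vee$. Its $F$-structure will be specified at the end of this section. Objects attached to $\mc H$ carry a prime.

We construct maps $\nu_a:\mc U_a(L)\to\mc U'_a(L)$, separately for each $L$-simple factor of $\mc G_\Sc$.

\emph{Case I: the factor has no multipliable orbits.} Over $K$ it is a pinned Chevalley group $\mc G_0$, defined over $\Z$, on which $P$ acts by pinned automorphisms. There is a Chevalley system with $\sigma\circ x_\alpha=x_{\sigma\alpha}$ for all $\sigma\in P$ and all roots $\alpha$ \cite[4.1.3]{BrTi2}. By \cite[\S8]{Ste}, $\mc G^\flat=(\mc G_0\otimes\F_p)^P$ is a connected semisimple $\F_p$-group, with root homomorphisms $x_a(z)=\prod_{\alpha\in a}x_\alpha(z)$. Let $\mc H_0$ be the Chevalley group of the corresponding factor of $\mc H_\Sc$. The character $a'$ restricts to $|a|$ times the root $a$ of $\mc G^\flat$, and $\nu$ sends the coroot $\sum_{\alpha\in a}\alpha^\vee$ to $|a|\,a'^\vee$. As $|a|$ is a power of $p$, the isogeny theorem \cite[Theorem 9.6.5]{Spr} provides a unique pinned isogeny
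\[
\iota:\mc G^\flat\to\mc H_0\otimes\F_p
\]
that equals $\nu$ on the torus. It satisfies
\begin{equation}\label{eq:iota}
\iota(x_a(z))=x'_a(z^{|a|})
\end{equation}
for simple $a$, and hence up to a sign for all $a$. We choose the signs of the Chevalley system $(x'_a)$ so that \eqref{eq:iota} always holds. An element of $\mc U_a(L)$ has the form $u=\prod_{\alpha\in a}x_\alpha(u_\alpha)$ with $u_{\sigma\alpha}=\sigma(u_\alpha)$. We put
\[
\nu_a(u)=x'_a\big(\textstyle\prod_{\alpha\in a}u_\alpha\big),\qquad \varphi_a(u)=v(u_\alpha).
\]

\emph{Case II: the factor has multipliable orbits.} Then $p=2$ and the factor is $\Res_{E_0/L}SU_{2n+1}(E/E_0)$, where $L\subset E_0\subset E\subset K$. We use the hermitian form $\sum_{i=-n}^n(-1)^i\bar y_i z_{-i}$ and the standard pinning. The corresponding factor of $\mc H_\Sc$ is $Sp_{2n}$, and
\[
\nu\big(\mr{diag}(t_i)\big)=\mr{diag}(\Nm_{E/L}t_i)_{i\ne0}.
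\]
For $u\in\mc U_a(L)$ we put
\[
\begin{array}{lll}
\nu_a(u)=x'_a(\Nm_{E/L}u_{ij}), & \varphi_a(u)=v(u_{ij}) & \text{if } e_i-e_j\in a,\ ij\neq0,\\[1mm]
\nu_a(u)=x'_a(\Nm_{E/L}u_{i,-i}), & \varphi_a(u)=v(u_{i,-i})/2 & \text{if } e_i-e_0\in a.
\end{array}
\]
In the second line, $w=u_{i,-i}$ is only subject to $w+\bar w=\pm u_{i0}\bar u_{i0}$, so it takes all values in $E$.

The $\varphi_a$ form the Chevalley--Steinberg valuation of $\mc G(L)$ \cite[4.2.2]{BrTi2}. We take it as the origin of the apartment $\A_L$ of $\mc T$ in the reduced building $\mc B(\mc G,L)$. The Chevalley system of $\mc H$ gives an origin in the apartment of $\mc T'$, and we identify the two apartments by means of $\nu$. Then $a'=m_a\alpha$ on $\A_L$, for $\alpha\in a$. Write
\[
U_{a,x,s}=\{u\in\mc U_a(L):\varphi_a(u)+\alpha(x)\ge s\},\qquad U_{a,x}=U_{a,x,0}.
\]
In both cases we find that
\begin{equation}\label{eq:filt}
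\nu_a\text{ is surjective and }\nu_a^{-1}(U'_{a,x,s})=U_{a,x,s/m_a}.
\end{equation}

Let $\mc N$ be the normalizer of $\mc T$ in $\mc G$. The pinning provides Tits representatives $\dot w\in\mc N(L)$ for $w\in W^P$, and likewise $\dot w'\in\mc N'(L)$. We extend $\nu$ to $\mc N(L)$ by $\nu(t\dot w)=\nu(t)\dot w'$. For $\gamma\in\Gamma$, let $\gamma^*$ be the $\gamma$-semilinear automorphism of $\mc G$ over $L$ that preserves the pinning and induces the natural action of $\gamma$ on the based root datum. Define $\gamma^*$ on $\mc H$ in the same way. We call the following pairs $(f,f')$ of automorphisms of $\mc G(L)$ and $\mc H(L)$ \emph{matching}:
\[
\big(\Ad(t),\Ad(\nu t)\big)\text{ for }t\in\mc T_\ad(L),\qquad \big(\Ad(\dot w),\Ad(\dot w')\big),\qquad(\gamma^*,\gamma^*).
\]
The symbol $\equiv$ means, in $\mc N'(L)$, equality modulo $\mc T'(L)_{r+}$. In $\mc U'_a(L)$ it means that the coordinates differ by a factor in $L^\times_{r+}$.

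\begin{lem}\label{lem:N}
\enuma{
\item $\nu$ induces a group isomorphism $\mc N(L)/\mc T(L)^{r+}\isom\mc N'(L)/\mc T'(L)_{r+}$.
\item Let $(f,f')$ be a matching pair. Then $f$ and $f'$ act in the same way on $\A_L$, $\nu\circ f\equiv f'\circ\nu$ on $\mc N(L)$ and $\nu_{f(a)}\circ f\equiv f'\circ\nu_a$ on $\mc U_a(L)$.
\item For $u\in\mc U_a(L)\setminus\{1\}$, let $m(u)=u_1uu_2$ be the unique element of $\mc N(L)$ with $u_i\in\mc U_{-a}(L)$. Write $m(\nu_a u)=u'_1\nu_a(u)u'_2$. Then $\nu(m(u))\equiv m(\nu_a u)$ and $\nu_{-a}(u_i)\equiv u'_i$.
}
\end{lem}
\begin{proof}
(a) The multiplication of $\mc N(L)$ is determined by the action of $W^P$ on $\mc T(L)$, the braid relations, and the elements $\dot s_a^2\in\mc T(L)$ for simple $a\in\Psi$. The same holds for $\mc N'(L)$. If $p$ is odd, then $\nu(\dot s_a^2)=a'^\vee((-1)^{|a|})=(\dot s'_a)^2$. If $p=2$, then $\nu(\dot s_a^2)$ and $(\dot s'_a)^2$ have order at most two, so they lie in $\mc T'(L)_{r+}$. Now apply Lemma \ref{lem:torus}.

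(b) In both cases $\Ad(t)$ multiplies the coordinate of $\nu_a(u)$ by $a'(t)=a'(\nu t)$. It multiplies $\dot w$ by the image of $t$ under $1-w:\mc T_\ad\to\mc T$, and that homomorphism commutes with $\nu$. This settles the pairs of the first kind.

The other pairs fix the origin of $\A_L$ and have the same linear parts. On $\mc N(L)$ the claim follows from (a) for $\Ad(\dot w)$, and from the definitions for $\gamma^*$. Furthermore $f$ and $f'$ permute the Chevalley systems up to signs. In Case II, $f$ acts on matrix entries by a signed permutation and a field isomorphism. Hence the coordinates of $\nu_{f(a)}(fu)$ and $f'(\nu_au)$ differ by a sign that does not depend on $u$. That suffices if $p=2$. If $p$ is odd, we are in Case I and by \eqref{eq:iota} the same sign compares $\iota(f(x_a(1)))$ with $f'(\iota(x_a(1)))$. But $\iota\circ f=f'\circ\iota$, because $\iota(\dot w)=\dot w'$ and because pinned isogenies are unique. So the sign is $1$.

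(c) By (b) we may assume that $a$ is simple. If $a$ is not multipliable, we compute in $SL_2(E)$, where $E$ is the field of definition of a root in $a$. If $u$ has coordinate $z$, then $m(u)=\mr{diag}(z,z^{-1})\dot s_a$ and the $u_i$ have coordinate $-1/z$. The claim follows from $\Nm_{E/L}(-1/z)=(-1)^{|a|}/\Nm_{E/L}(z)$. If $a$ is multipliable, we compute in $SU_3$. Let $w$ be the corner entry of $u$. Then $m(u)$ is antidiagonal with $w$ in the same corner, and the corner entries of the $u_i$ are $\pm1/\bar w$. Up to signs, $\Nm_{E/L}$ turns these into the above formulas for $SL_2(L)$ with $z=\Nm_{E/L}(w)$.
\end{proof}

The group $\Gamma_0$ acts on $\mc G(L)$ through the $\gamma^*$. A Frobenius element of $\Gamma$ acts as $\Ad(t\dot w)\circ\Fr^*$, for some $t\in\mc T_\ad(\breve F)$ and some $w\in W$ fixed by inertia. We let $\Gamma_0$ act on $\mc H(L)$ through the $\gamma^*$, and we let that Frobenius element act as $\Ad(\nu(t)\dot w')\circ\Fr^*$. By Lemma \ref{lem:N}(b) the two actions of $\Gamma$ on $\A_L$ agree. In particular the second one has finite image, so $\nu(t)\dot w'$ is basic. Therefore this action defines an inner form of the quasi-split $F$-group dual to $G^{\vee,P}$ \cite[\S5]{Kot}. That is the tame companion $\mc H$. Its Kottwitz invariant in $\pi_1(\mc H_\ad)_{\mb W_F}$ is the image of that of $\mc G$, and $\nu:\mc T\to\mc T'$ is defined over $F$.

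\section{Truncated stabilizers of points in the building}

A subscript $x$ indicates the stabilizer of a point $x$ of the reduced building. For $x\in\A_L$ we define
\begin{equation}\label{eq:J}
J_x(L)=\big\langle \mc T(L)^{r+},\ U_{a,x,(r/m_a)+}\ (a\in\Psi)\big\rangle,\qquad J'_x(L)=\mc H(L)_{x,r+}.
\end{equation}
We recall from \cite[6.4.9, 7.1.8 and 7.4.4]{BrTi1} that the pointwise stabilizer of a nonempty finite set $Y\subset\A_L$ equals
\begin{equation}\label{eq:BT}
\prod\nolimits_{a<0}U_{a,Y}\cdot\prod\nolimits_{a>0}U_{a,Y}\cdot\mc N(L)_Y,\qquad U_{a,Y}=\bigcap\nolimits_{y\in Y}U_{a,y},
\end{equation}
for any positive system and any order of the factors in the two products. The next result is the heart of the paper.

\begin{thm}\label{thm:theta}
For $x\in\A_L$ there is a unique group homomorphism
\[
\theta_x:\mc G(L)_x\to\mc H(L)_x/J'_x(L)
\]
that is induced by $\nu_a$ on every $U_{a,x}$ and by $\nu$ on $\mc N(L)_x$. It is surjective, and $\theta_{f(x)}\circ f=f'\circ\theta_x$ for every matching pair. Its kernel is
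\begin{equation}\label{eq:Iw}
J_x(L)=\prod\nolimits_{a<0}U_{a,x,(r/m_a)+}\cdot\mc T(L)^{r+}\cdot\prod\nolimits_{a>0}U_{a,x,(r/m_a)+},
\end{equation}
for any positive system and any order of the factors in the two products.
\end{thm}
\begin{proof}
First we assume that $\mc G$ is simply connected. Then $\mc G(L)_x$ is a parahoric subgroup, generated by the $U_{a,x}$ and the maximal bounded subgroup $\mc T(L)_0$ of $\mc T(L)$. We will construct a homomorphism that is given by $\nu_a$ and $\nu$ on these generators. This can be done for one $L$-simple factor at a time.

\emph{Case I.} Let $\mc O$ be the coordinate ring over $\Z$ of the big cell $\mc U^-\mc T\mc U^+$ of $\mc G_0$. We order the roots so that each orbit is consecutive, and we let $\xi_\alpha\in\mc O$ be the resulting root coordinates. The monomials $\chi\prod_\alpha\xi_\alpha^{n_\alpha}$, with $\chi\in X^*(\mc T)$, form a basis of $\mc O$. Root subgroups from the same orbit commute, so $P$ permutes this basis. We give such a monomial the weight $\sum n_\alpha\alpha$; this grading comes from conjugation by $\mc T$.

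Let $\mc O'$ be the analogous ring for $\mc H_0$. We embed it in $\mc O$ by $\xi'_a\mapsto\prod_{\alpha\in a}\xi_\alpha$ and $X^*(\mc T')=X^*(\mc T)^P$. Then $\mc O'$ is precisely the span of the $P$-fixed monomials, and the same holds for $\mc O'\otimes\mc O'\subset\mc O\otimes\mc O$. By \eqref{eq:iota}, the restriction of $y\in\mc O'$ to the big cell of $\mc G^\flat$ is $y\circ\iota$. Consider the set
\[
B_x=\prod\nolimits_{a<0}U_{a,x}\cdot\mc T(L)_0\cdot\prod\nolimits_{a>0}U_{a,x},
\]
and define $\theta:B_x\to\mc H(L)_x$ by applying $\nu_a$ and $\nu$ to the factors. Thus $y(\theta g)=y(g)$ for all $y\in\mc O'$.

Suppose that $Q\in(\mc O\otimes\mc O)^P$ and $Q'\in\mc O'\otimes\mc O'$ are homogeneous of the same weight $\lambda$, and that they agree on the big cell of $\mc G^\flat\times\mc G^\flat$. We claim that
\begin{equation}\label{eq:key}
v\big(Q(g,h)-Q'(\theta g,\theta h)\big)\ge\delta-\lambda(x)\qquad\text{for all }g,h\in B_x.
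\end{equation}
Write $Q-Q'=Q_1+Q_2$, where $Q_1\in\mc O'\otimes\mc O'$ and $Q_2$ is an integral combination of sums over nontrivial $P$-orbits of monomials. On $\mc G^\flat\times\mc G^\flat$ all monomials in one orbit coincide, so $Q_2$ vanishes there. Then so does $Q_1$. Since $\iota$ is dominant, all coefficients of $Q_1$ are divisible by $p$. At $(g,h)$, a monomial of weight $\lambda$ has valuation at least $-\lambda(x)$. As $g$ and $h$ are $L$-rational, the sum over a nontrivial orbit is the trace of such a value from a proper extension of $L$. Now \eqref{eq:key} follows from Lemma \ref{lem:trace}(a).

The sum $2\rho$ of the positive roots is the same character for $\mc G_0$ and for $\mc H_0$. The element $2\rho\in\mc O$ extends to a regular function $\Delta$ on $\mc G_0$, namely a highest weight matrix coefficient, and $\mc O=\Z[\mc G_0][\Delta^{-1}]$. Define $\Delta'$ on $\mc H_0$ likewise, and put $D(g,h)=\Delta(gh)$ and $D'(g',h')=\Delta'(g'h')$. Let $y\in\mc O'$ be a character or one of the $\xi'_a$, and let $\lambda$ be its weight. For large $k$, the functions
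\[
Q(g,h)=D(g,h)^k\,y(gh),\qquad Q'(g',h')=D'(g',h')^k\,y(g'h')
\]
belong to $(\mc O\otimes\mc O)^P$ and to $\mc O'\otimes\mc O'$, and they have weight $\lambda$. Because $\iota$ is a homomorphism, \eqref{eq:key} applies both to $(D,D')$, in weight $0$, and to $(Q,Q')$.

Suppose that $g,h$ and $gh$ lie in $B_x$. Then $D(g,h)$ is a unit, and hence so is $D'(\theta g,\theta h)$. Thus $\theta g\cdot\theta h$ lies in the big cell of $\mc H$. After division by the $k$-th powers of these two units, which agree up to valuation $\delta$, we obtain
\[
v\big(y(\theta(gh))-y(\theta g\cdot\theta h)\big)\ge\delta-\lambda(x).
\]
So the corresponding factors of $\theta(gh)$ and $\theta g\cdot\theta h$ are congruent modulo $\mc H(L)_{x,\delta}$. That is a normal subgroup of $\mc H(L)_x$, contained in $J'_x(L)$. Hence, modulo $J'_x(L)$,
\begin{equation}\label{eq:chunk}
\theta(gh)=\theta(g)\theta(h)\qquad\text{whenever }g,h,gh\in B_x.
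\end{equation}

We extend $\theta$ by Weil's argument. The set $B_x$ is the preimage of the big cell of the reductive quotient of $\mc G(L)_x$, which is a connected group over an algebraically closed field. So any finitely many translates of $B_x$ have a common point. For $g\in\mc G(L)_x$ choose $c\in B_x\cap g^{-1}B_x$ and put $\theta_x(g)=\theta(gc)\theta(c)^{-1}$. By \eqref{eq:chunk}, two choices $c,c_1$ give the same result if $c_1\in cB_x$, and any two choices can be compared in this way with a third. If $c$, $hc$ and $ghc$ lie in $B_x$, then
\[
\theta_x(gh)=\theta(ghc)\theta(hc)^{-1}\theta(hc)\theta(c)^{-1}=\theta_x(g)\theta_x(h).
\]
Thus $\theta_x$ is a homomorphism, and by \eqref{eq:chunk} it extends $\theta$.

\emph{Case II.} Put $d=[E:L]$ and write $x=(x_i)$ with $x_{-i}=-x_i$. As a point of the apartment of $Sp_{2n}$, $x$ has coordinates $dx_i$. Every $g\in\mc G(L)_x$ satisfies $v(g_{ij})\ge x_j-x_i$, because the generators do. Hence
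\[
\theta(g)=(\Nm_{E/L}\,g_{ij})_{i,j\ne0}
\]
lies in the order $\mf A=\{y\in M_{2n}(L):v(y_{ij})\ge d(x_j-x_i)\}$. Let $\mf A_\delta$ be the ideal obtained by adding $\delta$ to these bounds.

Lemma \ref{lem:trace} shows that $v(\Nm_{E/L}(z+\bar z))\ge d\,v(z)+\delta$, that is, $v(z+\bar z)\ge v(z)+\delta/d$ for all $z\in E$. For $j\ne0$ the $j$-th column of $g$ is isotropic, so
\[
g_{0j}\bar g_{0j}=\sum\nolimits_{i>0}\pm\big(\bar g_{ij}g_{-i,j}+g_{ij}\bar g_{-i,j}\big).
\]
Therefore $v(g_{0j})\ge x_j+\delta/2d$. The same argument for rows gives $v(g_{i0})\ge-x_i+\delta/2d$ for $i\neq0$. We apply Lemma \ref{lem:trace}(b) to $(gh)_{ij}=\sum_k g_{ik}h_{kj}$. The norm of the term with $k=0$ has valuation at least $d(x_j-x_i)+\delta$, so $\theta(gh)=\theta(g)\theta(h)$ in $\mf A/\mf A_\delta$. Since $v(2)\ge\delta$, $\theta$ agrees modulo $\mf A_\delta$ with $\nu_a$ on $U_{a,x}$ and with $\nu$ on $\mc T(L)_0$. Hence it takes values in the image of $Sp_{2n}(L)_x$ in $(\mf A/\mf A_\delta)^\times$, which is $Sp_{2n}(L)_x/Sp_{2n}(L)_{x,\delta}$. This gives $\theta_x$.

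\emph{The general case.} We have obtained a homomorphism $\theta_x^\Sc$ on $\mc G_\Sc(L)_x$. The group $\mc N_\Sc(L)_x$ is generated by $\mc T_\Sc(L)_0$ and the elements $m(u)=u_1uu_2$ that fix $x$, and for those $u\in U_{a,x}$ and $u_i\in U_{-a,x}$. So $\theta^\Sc_x=\nu$ on $\mc N_\Sc(L)_x$, by Lemma \ref{lem:N}(c). By Lemma \ref{lem:N}(b), the $\theta_x^\Sc$ are equivariant for matching pairs, as one checks on generators.

By \eqref{eq:BT}, every element of $\mc G(L)_x$ is the product of the image of some $g\in\mc G_\Sc(L)_x$ and some $n\in\mc N(L)_x$. We send it to $\theta_x^\Sc(g)\nu(n)$. This is well-defined because $\theta_x^\Sc=\nu$ on $\mc N_\Sc(L)_x$, and it is multiplicative by the equivariance. Uniqueness and equivariance of $\theta_x$ are clear from \eqref{eq:BT} and Lemma \ref{lem:N}(b). Surjectivity follows from \eqref{eq:BT} for $\mc H$, together with \eqref{eq:filt} and Lemma \ref{lem:N}.

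Clearly $J_x(L)\subset\ker\theta_x$. Conversely, suppose that $u^-u^+n$ is as in \eqref{eq:BT} and lies in $\ker\theta_x$. As $J'_x(L)$ is normal in $\mc H(L)_x$ and is contained in $\mc U'^+\mc T'\mc U'^-$, we find $\nu(n)\in\mc U'^+\mc T'\mc U'^-$. Hence $n\in\mc T(L)$. By the uniqueness of coordinates on the big cell of $\mc H$, the image of each factor of $u^-u^+n$ lies in $J'_x(L)$. Now \eqref{eq:filt} and Lemma \ref{lem:torus} yield \eqref{eq:Iw}.
\end{proof}

We descend to $F$. By unramified and tame descent \cite{KaPr,Pra}, $\mc B(\mc G,F)=\mc B(\mc G,L)^\Gamma$, the apartment of $\mc S$ is $\A=\A_L^\Gamma$, and $J'_x(L)^\Gamma=H_{x,r+}$ for $x\in\A$. We define
\[
J_x=G_x^{r+}=J_x(L)^\Gamma,\quad J'_x=H_{x,r+},\quad \bar G_x=G_x/J_x,\quad \bar H_x=H_x/J'_x .
\]
The group $J_x(L)$ is open in $\mc G(L)_{x,0+}$, with equality if $r=0$. So $J_x$ is open in $G_{x,0+}$, with equality if $r=0$. Further we write $N=\mc N(F)$ and $T^{r+}=\mc T(F)\cap\mc T(L)^{r+}$. For $x,y\in\A$, let $C_{x,y}$ be the image of $G_x\cap G_y$ in $\bar G_x\times\bar G_y$.

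Via the Greenberg functor, the quotients of a parahoric subgroup of $\mc G(L)$ by its congruence subgroups are algebraic groups over $\overline{\F}_p$. We call a subgroup \emph{connected} if its images in all these quotients are closed and connected.

\begin{lem}\label{lem:H1}
Let $x\in\A$ and let $A$ be a $\Gamma$-stable, open, connected subgroup of $\mc G(L)_{x,0+}$. Then $H^1(\Gamma,A)=1$. In particular $H^1(\Gamma,J_x(L)\cap J_y(L))=1$ for all $y\in\A$, and $H^1(\Gamma,\mc T(L)^{r+})=1$.
\end{lem}
\begin{proof}
The group $A$ contains a congruence subgroup. So it has a complete filtration by $\Gamma$-stable normal subgroups whose successive quotients are connected unipotent groups. Refining it by derived series, we may assume that these are commutative. It suffices to treat one such quotient $A_1$. There $|\Gamma_0|$ is invertible, so $H^1(\Gamma_0,A_1)=0$ and averaging is an algebraic projection onto $A_1^{\Gamma_0}$. The latter group is therefore connected, and Lang's theorem shows that $H^1(\Gamma/\Gamma_0,A_1^{\Gamma_0})=0$.

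The group $\mc T(L)^{r+}$ is connected, because it is the image of the connected group $X\otimes K^{r+}$ under a homomorphism of tori. So the first claim, for the reductive group $\mc T$, applies to it. By \eqref{eq:Iw} and the uniqueness of coordinates, $J_x(L)\cap J_y(L)$ is generated by $\mc T(L)^{r+}$ and filtration subgroups of the $\mc U_a(L)$. These are connected, and hence so is the group they generate.
\end{proof}

The same proof applies to $\mc H$.

\begin{prop}\label{prop:descent}
\enuma{
\item $\mc T'$ contains a maximal $F$-split torus of $\mc H$. Its apartment is $\A$, with the same chambers as for $G$.
\item $\nu$ induces an isomorphism $N/T^{r+}\to N'/T'_{r+}$ that respects the actions on $\A$. For $x\in\A$, $\theta_x$ induces an isomorphism $\bar G_x\to\bar H_x$. It equals $\nu$ on $N_x$, and
\[
\theta_{nx}(ngn^{-1})=\nu(n)\theta_x(g)\nu(n)^{-1}\qquad(n\in N,\ g\in G_x).
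\]
\item $\theta_x\times\theta_y$ maps $C_{x,y}$ onto $C'_{x,y}$.
}
\end{prop}
\begin{proof}
(a) Take $\Gamma_0$-invariants in Lemma \ref{lem:N}(a) for $\mc G_\Sc$. That shows that $\mc G$ and $\mc H$ have the same affine Weyl group over $\breve F$, acting on $\A_L^{\Gamma_0}$. So they have the same chambers there. By unramified descent \cite[\S\S9.2--9.3]{KaPr}, the chambers over $F$ are the fixed point sets of the Frobenius-stable chambers over $\breve F$. Since $\mc S\subset\mc T$, there is such a chamber in $\A_L^{\Gamma_0}$. Hence the semisimple $F$-rank of $\mc H$ is $\dim\A$, and the claims follow.

(b) Take $\Gamma$-invariants in Lemma \ref{lem:N}(a) and Theorem \ref{thm:theta}, using Lemma \ref{lem:H1}.

(c) Over $L$ this follows from \eqref{eq:BT} for $Y=\{x,y\}$, from \eqref{eq:filt} and from Lemma \ref{lem:N}, because $\theta_x$ and $\theta_y$ are induced by the same maps on the factors of \eqref{eq:BT}. The image of $\mc G(L)_x\cap\mc G(L)_y$ is its quotient by $J_x(L)\cap J_y(L)$. By Lemma \ref{lem:H1} the group of $\Gamma$-invariants in that image is $C_{x,y}$, and similarly for $\mc H$.
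\end{proof}

\section{Isomorphisms of Hecke rings}\label{sec:Hecke}

The group $N$ surjects onto the Iwahori--Weyl group of $G$ \cite{Ric}. Hence the Bruhat decomposition takes the following form. For $x,y\in\A$ we have $G_x\backslash G/G_y=N_x\backslash N/N_y$, and
\begin{equation}\label{eq:Bruhat}
G=(G_w\cap G_x)\,N\,G_y
\end{equation}
if $w,x\in\A$ are \emph{adjacent}, i.e.\ lie in the closure of one chamber. By Proposition \ref{prop:descent}(a) the same holds for $H$. Since $J_x$ is normal in $G_x$ and $nJ_xn^{-1}=J_{nx}$, the rule $J_{gx}=gJ_xg^{-1}$ defines $J_x$ for every point of $\mc B(\mc G,F)$.

A vector $\lambda$ in the translation space of $\A$ determines opposite parabolic subgroups $MU$ and $MU^-$ of $G$, where the roots in $U$ are positive on $\lambda$. Taking $\Gamma$-invariants in \eqref{eq:Iw}, we obtain
\begin{equation}\label{eq:IwF}
J_y=(J_y\cap U)(J_y\cap M)(J_y\cap U^-).
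\end{equation}
When $y$ moves to infinity in the direction $\lambda$, the first factor increases to $U$, the second is constant and the third decreases to $\{1\}$. With $\lambda=x-z$ it follows that
\begin{equation}\label{eq:convex}
J_y\subset J_xJ_z\qquad\text{for all }y\in[x,z].
\end{equation}

Let $e_x$ be the Haar probability measure of $J_x$. We denote the free $\Z[1/p]$-module spanned by the measures $e_xge_y$, for $g\in J_x\backslash G/J_y$, by $\mc E(x,y)$. Convolution gives products $\mc E(w,x)\times\mc E(x,y)\to\mc E(w,y)$.

\begin{thm}\label{thm:Hecke}
Let $x,y\in\A$.
\enuma{
\item The formula
\[
J_x\,g_1ng_2\,J_y\mapsto J'_x\,\theta_x(g_1)\nu(n)\theta_y(g_2)\,J'_y\qquad(g_1\in G_x,\ n\in N,\ g_2\in G_y)
\]
defines a bijection $J_x\backslash G/J_y\to J'_x\backslash H/J'_y$. Let $\Theta:\mc E(x,y)\to\mc E'(x,y)$ be the linear bijection that matches the basis elements accordingly.
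\item The maps $\Theta$ respect convolution.
\item Corresponding double cosets contain equally many cosets of $J_y$ and of $J'_y$. The bijection induces a ring isomorphism $\Z[J_x\backslash G/J_x]\isom\Z[J'_x\backslash H/J'_x]$.
}
\end{thm}
\begin{proof}
(a) The orbits of $\bar G_x\times\bar G_y$ on $J_x\backslash G/J_y$ are indexed by $N_x\backslash N/N_y$, which $\nu$ identifies with $N'_x\backslash N'/N'_y$. The stabilizer of $J_xnJ_y$ is the set of pairs $(g_1,g_2)$ such that $(g_1,ng_2n^{-1})\in C_{x,ny}$. By Proposition \ref{prop:descent}, $\theta_x\times\theta_y$ maps it onto the stabilizer of $J'_x\nu(n)J'_y$. So the formula, for $n$ in a set of representatives, defines a bijection. It then holds for all $n$, because $\theta_x$ and $\theta_y$ agree with $\nu$ on $N_x$ and $N_y$.

(b) Call $f\in\mc E(w,x)$ \emph{good} if $\Theta(ff_1)=\Theta(f)\Theta(f_1)$ for all $y\in\A$ and all $f_1\in\mc E(x,y)$. Products of good elements are good. By (a) and Proposition \ref{prop:descent}(b), the elements $ge_x$ with $g\in G_x$ and $ne_x=e_{nx}ne_x$ with $n\in N$ are good. Every basis element is a product of these and one element $e_xe_z$ with $x,z\in\A$. By \eqref{eq:convex} we have $e_xe_z=e_xe_ye_z$ for $y\in[x,z]$. Subdividing that segment, we see that it suffices to prove that $e_we_x$ is good when $w$ and $x$ are adjacent.

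In that case $J_x\subset G_{x,0+}\subset G_w$. The image of $J_x$ in $\bar G_w$ is the finite group
\[
I=\{k\in\bar G_w:(k,1)\in C_{w,x}\}.
\]
By Proposition \ref{prop:descent}(c), $\theta_w(I)$ is the image of $J'_x$ in $\bar H_w$. By \eqref{eq:Bruhat}, a basis element of $\mc E(x,y)$ can be written as
\[
f_1=e_x\,hng\,e_y=h\,e_xe_z\,ng,\qquad h\in G_w\cap G_x,\ n\in N,\ g\in G_y,\ z=ny.
\]
Again by Proposition \ref{prop:descent}(c), there is an $h'\in H_w\cap H_x$ that lifts both $\theta_w(h)$ and $\theta_x(h)$. Now $e_we_xf_1=|I|^{-1}\sum_{k\in I}hk\,e_we_z\,ng$, and therefore
\begin{align*}
\Theta(e_we_xf_1)&=|I|^{-1}\sum\nolimits_{k\in I}h'\theta_w(k)\,e'_we'_z\,\nu(n)\theta_y(g)\\
&=h'\,e'_we'_xe'_z\,\nu(n)\theta_y(g)\\
&=(e'_we'_x)\big(h'e'_xe'_z\,\nu(n)\theta_y(g)\big)=\Theta(e_we_x)\Theta(f_1).
\end{align*}

(c) The double coset of $g_1ng_2$ contains $[J_x:J_x\cap J_z]$ cosets of $J_y$, where $z=ny$. The inverse of this index is the coefficient of $e_z$ in $e_ze_xe_z$, so by (b) it is the same for $G$ and for $H$. For $x=y$, the standard basis of the Hecke ring is obtained by multiplying the $e_xge_x$ by these indices.
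\end{proof}

Part (c) can fail for $r=\delta$. Take $F=\Q_2$, $E=\Q_2(\sqrt2)$ and $\mc G=\Res_{E/F}SL_2$. Then $\mc H=SL_2$, $b=2$ and $\delta=1$. For $r=1$ and $x$ the origin, $J_x$ and $J'_x$ are the principal congruence subgroups modulo $2\mf o_E$ and modulo $4\Z_2$. The invertible elements of the standard bases of their Hecke rings form the groups $SL_2(\mf o_E/2)$ and $SL_2(\Z/4)$. The first is generated by involutions, while the second has a cyclic quotient of order four. So no ring isomorphism matches these bases.

\section{Representations and Langlands parameters of small depth}

To pass from Hecke rings to representations we use an Euler characteristic on the building, as in \cite{MeSo,BKV}. The idea to argue along geodesics is taken from \cite{BeSa}.

\begin{lem}\label{lem:sub}
$\Rep_\Lambda^{\le r}(G)$ is closed under taking subrepresentations.
\end{lem}
\begin{proof}
The hyperplanes $\{y:a'(y)=r+s\}$, with $a\in\Psi$ and $s\in v(L^\times)$, cut the facets of $\A$ into cells. This subdivision is $N$-invariant, so it extends to a locally finite, $G$-invariant subdivision of $\mc B(\mc G,F)$. By \eqref{eq:filt}, $J_y$ is a fixed group $J_\sigma$ for all $y$ in an open cell $\sigma$, and $J_y\subset J_\sigma$ for $y\in\bar\sigma$. For a closed metric ball $\Sigma$ in the building we put
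\[
u_\Sigma=\sum\nolimits_\sigma\chi_c(\sigma\cap\Sigma)\,e_\sigma ,
\]
where $\chi_c$ is the Euler characteristic with compact supports, which is additive on semi-algebraic sets. We claim that $u_\Sigma e_x=e_x$ for all $x\in\Sigma$.

The measure $e_\sigma e_x$ is the uniform probability measure $\mu_Z$ on the set $Z=J_\sigma J_x$. Thus $u_\Sigma e_x=\sum_Zc_Z\mu_Z$, where $Z$ runs through the finitely many sets $J_yJ_x$ with $y\in\Sigma$, and
\[
c_Z=\chi_c\{y\in\Sigma:J_yJ_x=Z\}.
\]
For each such $Z$, the set $\{y\in\Sigma:J_yJ_x\subset Z\}$ is compact, and by \eqref{eq:convex} it is star-shaped with centre $x$. Hence it is contractible and $\sum_{Z_1\subset Z}c_{Z_1}=1$. The smallest $Z$ is $J_x$. By induction $c_{J_x}=1$ and all other $c_Z$ vanish, which proves the claim.

Every vector $\xi$ in an object of $\Rep_\Lambda^{\le r}(G)$ is a finite sum of vectors fixed by groups $J_{x_i}$. If $\Sigma$ contains all the $x_i$, then $\xi=u_\Sigma\xi$. So $\xi$ is a sum of $J_\sigma$-fixed vectors from the subrepresentation that it generates.
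\end{proof}

Since $a'=m_a\alpha$ on $\A$, a vector $\lambda$ as in \eqref{eq:IwF} determines corresponding parabolic subgroups $Q=MU\subset G$ and $Q'=M'U'\subset H$. All conjugacy classes of parabolic subgroups arise in this way. The group $\mc M'$ is the tame companion of $\mc M$, and $M_x^{r+}=J_x\cap M$. By \eqref{eq:BT}, $\theta_x$ restricts to a map from $\mc M(L)\cap\mc G(L)_x$ to the corresponding quotient for $\mc M'$, and this map does not change when $x$ is moved in the direction $\lambda$. With these restrictions, and with $\A$ as an apartment of a partially enlarged building, all the above arguments apply to $M$ and $M'$.

\begin{thm}\label{thm:equiv}
There is an equivalence of categories $\Rep_\Lambda^{\le r}(G)\to\Rep_\Lambda^{\le r}(H):V\mapsto V'$, with natural identifications $V^{J_x}=V'^{J'_x}$ under which $f\in\mc E(x,y)$ acts as $\Theta(f)$. It has the following properties.
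\enuma{
\item The action of $z\in Z(G)$ on $V$ corresponds to that of $\nu(z)\in Z(H)$ on $V'$.
\item The equivalences for $G$ and $M$ commute with Jacquet restriction and parabolic induction. If $\Lambda$ contains $\sqrt p$, this also holds for the normalized functors.
\item Let $\Lambda=\C$ and let $V$ be irreducible. Then $V$ is supercuspidal, square-integrable modulo the centre, or tempered if and only if $V'$ is so. If $\mc G$ is semisimple, the formal degrees agree for Haar measures with $\mr{vol}(J_x)=\mr{vol}(J'_x)$.
}
\end{thm}
\begin{proof}
By Lemma \ref{lem:sub}, $\Rep_\Lambda^{\le r}(G)$ is an abelian category with direct sums. The compact inductions $\mr{ind}_{J_x}^G\Lambda$, for $x\in\A$, form a family of finitely generated projective generators. Hence $V\mapsto(V^{J_x})_{x\in\A}$ is an equivalence with the category of modules over the system $\Lambda\otimes\mc E(x,y)$. The same holds for $H$, so Theorem \ref{thm:Hecke} provides the equivalence.

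(a) This follows from $\Theta(ze_x)=\nu(z)e'_x$.

(b) Write $x_t=x+t\lambda$. We first check that both functors preserve our categories. By the Iwasawa decomposition $\mc B(\mc G,F)=Q\cdot\A$. So the Jacquet module $V_U$ is generated over $M$ by the images of the $V^{J_x}$ with $x\in\A$, and it lies in $\Rep_\Lambda^{\le r}(M)$. Conversely, let $V_1\in\Rep_\Lambda^{\le r}(M)$ and let $\xi\in V_1$ be fixed by $J_x\cap M$. By \eqref{eq:IwF}, $\mr{Ind}_Q^GV_1$ contains a $J_{x_t}$-fixed function with support in $Q(J_{x_t}\cap U^-)$ and value $\xi$ on $J_{x_t}\cap U^-$. These groups shrink to $\{1\}$ as $t\to\infty$. So the $MU^-$-translates of such functions span $C_c^\infty(U^-,V_1)$, and their $G$-translates span $\mr{Ind}_Q^GV_1$.

For $s>t$, the operator $e_{x_s}$ acts on $V^{J_{x_t}}$ by averaging over $J_{x_s}\cap U$. The projections to $V_U$ therefore induce a map
\begin{equation}\label{eq:Jac}
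\varinjlim\nolimits_t V^{J_{x_t}}\to(V_U)^{J_x\cap M}.
\end{equation}
It is injective because the groups $J_{x_s}\cap U$ exhaust $U$. It is surjective because every vector in $V^{J_x\cap M}$ is fixed by $J_{x_t}\cap U^-$ for large $t$. For the same reason, the operator $e_{J_x\cap M}\,m\,e_{J_y\cap M}$ on $V_U$, with $m\in M$, is induced by $e_{x_s}me_{y_t}$ for $s\gg t$. Write $m=g_1ng_2$ as in Theorem \ref{thm:Hecke}(a), with all three factors in $M$. Then one element $m'\in M'$ represents the image of the double coset of $m$, both for $(M,x,y)$ and for all the triples $(G,x_s,y_t)$. Hence \eqref{eq:Jac} gives a natural isomorphism $(V_U)'\cong V'_{U'}$. The statement for induction follows by passing to right adjoints.

The modulus character of $Q$ is trivial on $M\cap G_x$. On $n\in N\cap M$ it is determined by the value at $nx-x$ of the sum of the roots in $U$. That sum equals the sum of the roots $a'$ in $U'$. So the normalizations match as well.

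(c) Pick $x$ with $V^{J_x}\ne0$, and pick $\xi\in V^{J_x}$ and $\xi^\vee\in(V^{J_x})^*$ with $\langle\xi^\vee,\xi\rangle=1$. They define matrix coefficients $c(g)=\langle\xi^\vee,e_xge_x\xi\rangle$ of $V$ and $c'$ of $V'$. These take the same values on corresponding double cosets, and by Theorem \ref{thm:Hecke}(c) such double cosets have the same volume. The map $\nu$ restricts to an isogeny between the maximal $F$-split central tori. So it maps a cocompact lattice $Z_0$ in the first of these isomorphically to a cocompact lattice in $Z(H)$, and the bijection of double cosets is $Z_0$-equivariant. Thus $c$ has compact support, is $L^2$, or is $L^{2+\epsilon}$ for all $\epsilon>0$ modulo the centre if and only if the same holds for $c'$. Finally, the bijection of double cosets commutes with inversion, and for semisimple $\mc G$ the inverse of the formal degree is $\int_Gc(g)c(g^{-1})\,dg$.
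\end{proof}

The definitions of $J_x$ and $\Rep^{\le r}_\Lambda(G)$ do not involve \eqref{eq:C}. In the next theorem we drop that assumption.

\begin{thm}\label{thm:general}
Let $\mc G$ be arbitrary. There is a central extension $1\to\mc D\to\mc G_1\to\mc G\to1$, where $\mc D$ is a tame induced torus and $\mc G_1$ satisfies \eqref{eq:C}. Let $\mc H$ be the tame companion of $\mc G_1$. Then $\ker(H^\vee\to D^\vee)=G^{\vee,\mb P_F}$, and $\Rep_\Lambda^{\le r}(G)$ is equivalent to the full subcategory of $\Rep_\Lambda^{\le r}(H)$ on which $\nu(\mc D(F))$ acts trivially.
\end{thm}
\begin{proof}
We adapt the construction of $z$-extensions. Let $\Gamma_1$ be the quotient by $P$ of the finite group through which $\mb W_F$ acts on the based root datum. Then $\Pi=\pi_1(\mc G)_P$ is a $\Gamma_1$-module. Embed its torsion subgroup in the injective module $(\Q/\Z)[\Gamma_1]^k$, extend this map to $\Pi$, and let $\Pi_1$ be the pullback of $\Q[\Gamma_1]^k$. Then $\Pi_1$ is a torsion-free extension of $\Pi$ by $\Z[\Gamma_1]^k$.

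The lattice $X_1=X\times_\Pi\Pi_1$, with coroots $(\alpha^\vee,0)$ and the roots of $\mc G$, defines a central extension $\mc G_1$ of $\mc G$ by the torus $\mc D$ with $X_*(\mc D)=\Z[\Gamma_1]^k$. The fields $K,L$ and the number $b$ are the same for $\mc G_1$ as for $\mc G$. We have $(X_1)_P=X_P\times_\Pi\Pi_1$. A torsion element of this group lies in $\ker(X_P\to\Pi)$, which is freely generated by the images of the orbits of simple coroots. Hence $\mc G_1$ satisfies \eqref{eq:C}. The statement about dual groups follows by taking $P$-invariants in $G^\vee=\ker(G_1^\vee\to D^\vee)$.

As $\mc D$ is induced, $G=G_1/\mc D(F)$. By Theorem \ref{thm:equiv}(a), it remains to check that the group $J_{1,x}\subset G_1$ maps onto $J_x$. Over $L$ that is clear from \eqref{eq:J}, and by Theorem \ref{thm:theta} the kernel is
\[
A=\{z\in\mc D(L):\nu(z)\in\mc T'(L)_{r+}\}.
\]
The cokernel of the inclusion $X_*(\mc D)\to X_*(\mc T')$ is $X_P$, whose torsion is killed by $|P|$. In suitable bases we therefore have $\nu(z_1,z_2,\ldots)=(z_1^{d_1},z_2^{d_2},\ldots,1,\ldots,1)$, where the $d_i$ are powers of $p$. Since $v(p)>r$, the group $A$ is given by the conditions $v(z_i-1)>r/d_i$. So it is connected, and $H^1(\Gamma,A)=1$ by Lemma \ref{lem:H1} for $\mc D$.
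\end{proof}

We assume \eqref{eq:C} again and turn to the Galois side. Let $\Phi^{\le r}({}^LG)$ be the set of $G^\vee$-conjugacy classes of L-parameters $\mb W_F\times SL_2(\C)\to{}^LG$ that have a representative whose cocycle is trivial on $\mb W_F^{r+}$.

\begin{lem}\label{lem:par}
For any $r\in[0,b)$, the inclusion ${}^LH\to{}^LG$ induces a bijection $\Phi^{\le r}({}^LH)\to\Phi^{\le r}({}^LG)$, and $Z_{H^\vee}(\phi)=Z_{G^\vee}(\phi)$ for all $\phi\in\Phi^{\le r}({}^LH)$.
\end{lem}
\begin{proof}
The normal subgroup $\mb W_F^{r+}$ surjects onto $P$, so $H^\vee$ is its group of fixed points in $G^\vee$. A cocycle that is trivial on $\mb W_F^{r+}$ takes values in these fixed points. Any element that conjugates one such cocycle to another is fixed as well.
\end{proof}

For a torus, Theorem \ref{thm:equiv} matches a character $\chi$ of $T'$ with $\chi\circ\nu$. By the functoriality of the LLC for tori, that agrees with Lemma \ref{lem:par}. By Theorem \ref{thm:equiv}(b), the same holds for the cuspidal supports of principal series representations.

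For discrete series there is a numerical test. Let $\mc G$ be semisimple, $\pi$ square-integrable and $\phi$ a discrete parameter. Let $\phi_{\mr{St}}$ be the parameter of the Steinberg representation, and put
\[
c_G(\pi,\phi)=\frac{\mr{fdeg}(\pi)}{\mr{fdeg}(\mr{St})}\cdot\frac{|Z_{G^\vee}(\phi)|}{|Z_{G^\vee}(\phi_{\mr{St}})|}\cdot\left|\frac{\gamma(0,\Ad\circ\phi_{\mr{St}},\psi)}{\gamma(0,\Ad\circ\phi,\psi)}\right| ,
\]
for a nontrivial additive character $\psi$ of $F$. The formal degree conjecture \cite{HII,GrRe} predicts that, if $\phi$ is the parameter of $\pi$, then $c_G(\pi,\phi)$ is the dimension of the enhancement of $\phi$ attached to $\pi$.

\begin{cor}\label{cor:HII}
If $\pi\in\Rep_\C^{\le r}(G)$ and $\phi\in\Phi^{\le r}({}^LH)$, then $c_G(\pi,\phi)=c_H(\pi',\phi)$.
\end{cor}
\begin{proof}
The trivial representations of $M$ and $M'$ correspond, since all basis elements of the $\mc E(x,y)$ act on them as $1$. By Theorem \ref{thm:equiv}(b), so do $\mr{Ind}_Q^G\C$ and $\mr{Ind}_{Q'}^H\C$. The Steinberg representation is the only irreducible subquotient of $\mr{Ind}_Q^G\C$ that occurs for minimal $Q$ and for no other $Q$. So the Steinberg representations correspond, and by Theorem \ref{thm:equiv}(c) the first factors agree. The principal $SL_2$ of $H^\vee$ is principal in $G^\vee$, so $\phi_{\mr{St}}$ is the same for both groups. By Lemma \ref{lem:par} the second factors agree.

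Write $\mr{Lie}(G^\vee)=\mr{Lie}(H^\vee)\oplus\mf m$ as ${}^LH$-representations. The group $\mb W_F^{r+}$ has no nonzero invariants in $\mf m$. Hence the L-factor of $\mf m\circ\phi$ is $1$, and its Artin conductor only depends on its restriction to $\mb W_F^{r+}$. That restriction is the same for $\phi$ and for $\phi_{\mr{St}}$, so the contributions of $\mf m$ to the third factor cancel.
\end{proof}

\end{document}
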